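\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\Cal}{\operatorname{Cal}}
\newcommand{\Teich}{\operatorname{\sf Teich}}
\newcommand{\emb}{\hookrightarrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent{\bf #1:}}
\newcommand{\done}{\ $\blacksquare$}

\begin{document}

\begin{center}
{\LARGE\bf Symplectic embeddings of arbitrary shapes\\[2mm]
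into tori and hyperk\"ahler manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $M$ be a torus, or a hyperk\"ahler manifold of maximal holonomy
with $b_2\geq5$. A K\"ahler form on $M$ is called irrational if its
class is not proportional to a rational one. We prove that, when
$\dim M=2n$ is large, volume is the only obstruction to embedding a
compact subset of $\R^{2n}$ with connected complement symplectically
into $M$ with an irrational K\"ahler form. No condition is imposed on
the shape of the subset or on its symplectic capacities. This solves,
for such subsets and in high dimension, the problem of packing by
arbitrary shapes studied by Entov and Verbitsky. For a given subset and
a given volume, the conclusion also holds for all but finitely many
rational forms in a deformation class.
\end{abstract}

\tableofcontents

\section{Introduction}

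\subsection{The main theorem}

The volume of a $2n$-dimensional symplectic manifold is the integral of
$\omega^n/n!$. For a compact set $Z$ we write $Z\emb M$ if some
neighbourhood of $Z$ has a symplectic embedding which takes $Z$ into
$M$. A symplectic form on a closed manifold is called {\bf rational} if
its class is proportional to a rational class, and {\bf irrational}
otherwise. Hyperk\"ahler manifolds are assumed compact and of maximal
holonomy.

In this paper we show that on tori and hyperk\"ahler manifolds of large
dimension, with irrational forms, symplectic embeddings of domains
exist as soon as the volume permits.

\begin{theorem}\label{main}
There is an integer $n_0$ with the following property. Let $M$ be a
complex torus, or a hyperk\"ahler manifold with $b_2\geq5$, of real
dimension $2n\geq2n_0$. Let $Z\subset\R^{2n}$ be a compact set with
connected complement, and $V>\vol Z$. Then
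\[ Z\emb(M,\omega) \]
for every irrational K\"ahler form $\omega$ of volume $V$. The same
holds for the rational K\"ahler forms of volume $V$ on the deformations
of $M$, with finitely many exceptions up to symplectomorphism.
\end{theorem}

\noindent{\bf Proof:} See Section \ref{sec-teich}.\done

\medskip

The set $Z$ may be disconnected, so the theorem covers packings by any
finite collection of contractible domains. It also applies to every
closed Lagrangian submanifold of $\R^{2n}$, of any size. The hypothesis
on the complement is needed: a large round sphere does not embed into a
torus, because of the volume it encloses.

The proof has three parts. First, $Z$ embeds, with almost no loss of
volume, into the product of a polydisk and a surface of large genus.
Second, in high dimension many copies of such a product almost fill a
cube. The reason is that commutators acting in different coordinate
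planes can all be carried by the same handle, while each plane can be
used to create new handles. Third, the many copies are joined into one
long band, wound around a two-torus of very small area. This gives one
K\"ahler form for which $Z$ embeds, and the action of the mapping class
group on the symplectic Teichm\"uller space gives the others.

\subsection{Packings by arbitrary shapes}

Latschev, McDuff and Schlenk proved that a ball embeds into any linear
symplectic four-torus of larger volume (\cite{LMS}). Entov and
Verbitsky showed that packings of K\"ahler tori and hyperk\"ahler
manifolds by balls, and later by ellipsoids, are unobstructed
(\cite{EV1}, \cite{EV2}). Their proofs use K\"ahler cones of blow-ups,
which are not available for a general domain.

In \cite[Section 3.2]{EV1} they considered an arbitrary compact domain
$Z$ with $H^2(Z,\R)=0$, and the supremum $\nu(M,\omega,Z)$ of the
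fractions of the volume of $M$ filled by rescaled copies of $Z$. They
proved that this number is the same for all irrational forms in a
deformation class, and deduced that it equals 1 when $M$ is a torus and
$Z$ is a union of equal products of balls. Its value for other shapes
was left undetermined. Theorem \ref{main} says that
$\nu(M,\omega,Z)=1$ for every domain with connected complement, in high
dimension.

In particular, $M$ contains domains whose capacities are far larger
than its Gromov width.

\begin{corollary}
Let $M$ be as in Theorem \ref{main}, and $\omega$ an irrational
K\"ahler form. Then $(M,\omega)$ contains symplectic images of
star-shaped domains with arbitrarily large Hofer--Zehnder capacity. In
particular, the Hofer--Zehnder capacity of $(M,\omega)$ is infinite.
\end{corollary}

\noindent{\bf Proof:} By \cite{Sa}, which extends \cite{ABHS} to all
dimensions, for each $L$ there is a star-shaped domain of arbitrarily
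small volume all of whose closed characteristics have action at least
$L$. Hamiltonians which are constant on the rescaled copies of its
boundary show that its capacity is at least $L$.\done

\medskip

Infinite Hofer--Zehnder capacity was known for suitable forms on tori
(see \cite{HZ}), and on K3 surfaces and their Hilbert schemes
(\cite{Us}). Those examples come from hypersurfaces without closed
characteristics.

Several tools below have earlier sources. The relation between
commutators and Hamiltonian fibrations over surfaces appears in
\cite{En}. Edtmair used Banyaga's theorems, and half-rotations, to
construct packings in dimension four (\cite{Ed}). Merging commuting
commutators into one is familiar from \cite{BIP}. Cancelling a rotation
by opposite rotations of smaller discs comes from \cite{ABHS}.
Separating crossing bands in the fibre direction is used by Guth
(\cite{Gu}), and winding the graph of a Hamiltonian goes back to
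Lalonde and McDuff (\cite{LM}).

Our argument does not compute $n_0$, which depends on the commutator
length of one diffeomorphism of the disc. Nor does it decide whether
the exceptional rational forms exist.

\begin{question}
Does Theorem \ref{main} hold for the standard form on
$\R^{2n}/\Z^{2n}$?
\end{question}

\section{Hamiltonian fibrations: basic results}

This section fixes notation and collects the standard facts which we
need.

\subsection{Hamiltonian diffeomorphisms of a polydisk}

Let $D(\lambda)\subset\R^2$ be the closed round disc of area $\lambda$,
and $P^k(\lambda)=D(\lambda)^k$. Let $S(g,a)$ be the compact connected
surface of genus $g$ and area $a$ with one boundary circle, and
$T^2(a)$ the two-torus of area $a$.

For a polydisk $P$ with its standard form $\omega$, we denote by
$\Ham(P)$ the group of time-one maps of Hamiltonians $H(t,z)$ with
compact support in the interior. The sign convention is
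$\iota_X\omega=dH$. Thus the time-one map is the holonomy of the kernel
of $\omega+dH\wedge dt$ on $[0,1]\times P$. We denote it by $\exp H$
when $H$ is autonomous. The function $I=\pi|z|^2$ on $\R^2$ generates a
rotation of period 1.

The {\bf Calabi homomorphism} $\Cal:\Ham(P)\to\R$ is the integral of
$H$ over $[0,1]\times P$. We put $\|h\|=\inf\max|H|$, the infimum being
over all $H$ generating $h$. This function is symmetric, subadditive
and conjugation invariant.

\begin{theorem}\label{banyaga}
(\cite{Ba}; \cite{Sm} and Moser's theorem)
For a disc $D$, the kernel of $\Cal$ is the commutator subgroup of
$\Ham(D)$, and the group $\Ham(D)$ is contractible.\done
\end{theorem}

\subsection{Connections over a surface}

\begin{definition}
Let $\Sigma$ be an oriented surface and $\dim P=2k$. A
{\bf connection} is a 1-form $\theta$ on $\Sigma$ with values in
$C^\infty(P)$, viewed as a form on $\Sigma\times P$. Its
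{\bf curvature} is the $C^\infty(P)$-valued 2-form $R(\theta)$ on
$\Sigma$ such that
\[
(\sigma+\omega+d\theta)^{k+1}=(k+1)(\sigma+R(\theta))\wedge\omega^k
\]
for every 2-form $\sigma$ on $\Sigma$.
\end{definition}

For $\theta=A\,ds+B\,dt$ one has
$R(\theta)=(B_s-A_t-\{A,B\})\,ds\wedge dt$. The form
$\sigma+\omega+d\theta$ is symplectic if $\sigma+R(\theta)>0$. Where
the curvature vanishes, parallel transport identifies this form locally
with $\sigma+\omega$.

\begin{construction}\label{bundle}
Let $h_1,\dots,h_r\in\Ham(P)$ be generated by Hamiltonians
$H_i\geq-\eps_i$, where $\eps_i\geq0$, and suppose that $h_1\cdots h_r$
is a product of $g$ commutators. Take a surface $\Sigma$ of genus $g$
with one boundary circle, and $r$ disjoint discs in it, called
{\bf holes}. The relation defines a flat $P$-bundle over the complement
of the holes, with holonomy $h_i$ around the $i$-th hole and trivial
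holonomy along $\partial\Sigma$. It carries a closed 2-form induced by
$\omega$.

Extend it over the $i$-th hole, in polar coordinates $(s,t)$, by the
connection $\rho(s)H_i\,dt$. Here $\rho$ increases from 0 to 1, and
time is reparametrized so that $H_i\,dt$ vanishes near $t=0,1$. We
obtain a bundle $E\to\Sigma$ with a closed 2-form $\omega_E$, which is
a product near $\partial E$. The curvature vanishes outside the holes.
On the $i$-th hole it is $\rho'H_i\,ds\wedge dt$, so it is bounded
below by a non-positive 2-form of integral $-\eps_i$. Therefore
$\sigma+\omega_E$ is symplectic for a suitable area form $\sigma$ of
any prescribed area greater than $\sum\eps_i$. The construction can be
performed in smooth families.
\end{construction}

\section{Compact sets and surfaces of large genus}

In this section $k\geq1$ is arbitrary. We use coordinates $(s,t,z)$ on
$\R^{2k+2}=\R^2\times\R^{2k}$, with the form
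$\omega_0=ds\wedge dt+\omega$. The maps
\[ \delta_c(s,t,z)=(cs,t,\sqrt c\,z) \]
satisfy $\delta_c^*\omega_0=c\,\omega_0$.

\begin{definition}
Let $U\subset\R^{2k+2}$ be a bounded connected open set. A {\bf lid} of
$U$ is a non-empty open subset $L$ of a hyperplane $\{s=s_0\}$ near
which $U$ coincides with $\{s<s_0\}$. A {\bf tube} is a symplectic
embedding $e$ of $[-A,0]\times B$, where $B$ is a closed box in the
$(t,z)$-space, such that $e(s,t,z)=(s+s_0,t,z)$ for $s$ near 0, the
face $s=0$ goes to $L$, and all other points go to $U$.
\end{definition}

\begin{lemma}\label{tubes}
If $U$ has a lid, then for each $\eta>0$ there are finitely many
disjoint tubes of total volume greater than $\vol U-\eta$.
\end{lemma}

\noindent{\bf Proof:} The complement of a tube is again connected and
has a lid. So it suffices to find one tube of volume at least
$c\vol U$, where $c>0$ depends only on $k$.

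Take a fine cubical grid having $\{s=s_0\}$ among its hyperplanes.
Choose a family of its closed cubes which is connected through common
faces and covers half of the volume of $U$. We require that one cube
has its upper face in $L$, and that all cubes lie in $U$ apart from
this face. Enter through this face and walk around a spanning tree of
the family. The walk visits every cube, and crosses each face at most
once in each direction.

Rescale the grid to unit mesh. On each face mark two points, one for
each direction of crossing. At each marked point fix an affine
symplectic chart in which the face is $\{s=0\}$ and the crossing is in
the direction $-\partial_s$. We make these choices invariant under the
translations of the grid, and use translations as charts for the
downward crossings.

Inside each cube, represent the walk by disjoint arcs between marked
points; the last arc ends in the interior. The linear symplectic maps
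fixing a vector form a connected group. Hence, by the neighbourhood
theorem for isotropic submanifolds, each arc extends to a symplectic
embedding of $[-1,0]\times[-r,r]^{2k+1}$ into its cube, which agrees
with the chosen charts near the marked points. Only finitely many
patterns of arcs can occur in a cube. So one $r=r(k)>0$ serves for all
of them and makes the images disjoint. The pieces join into a tube
which fills a fraction at least $(2r)^{2k+1}$ of every cube of the
family.\done

\begin{theorem}\label{genus}
Let $Z\subset\R^{2k+2}$ be a compact set with connected complement, and
$V>\vol Z$. Then $Z\emb S(g,a)\times P^k(\lambda)$ for some
$g,a,\lambda$ with $a\lambda^k<V$.
\end{theorem}

\step{Proof. Step 1} We enclose $Z$ by a hypersurface which is
abstractly the graph of a Hamiltonian. Fix a small $\eta>0$. After an
affine symplectic map, $Z\subset\{s>0,\ 0<t<1\}$. Choose a bump
function $H(t,z)\geq0$, supported in $(0,1)\times\R^{2k}$ and equal to
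a constant $s_0>0$ on some open set, such that $\{0<s<H\}$ is connected
and contains $Z$. The set $U=\{0<s<H\}\setminus Z$ is connected by the
Mayer--Vietoris sequence, and it has a lid.

Let $e_i:[-A_i,0]\times B_i\to\R^{2k+2}$ be the tubes of Lemma
\ref{tubes}. Choose functions $0\leq b_i\leq A_i$, supported inside
$B_i$, with $\sum\int b_i>\vol U-\eta$. Replace the part of the graph
of $H$ over $B_i$ by the set of points $e_i(-b_i(t,z),t,z)$. The new
hypersurface $Y$ is parametrized by $(t,z)$, and $\omega_0$ restricts
to it as $\omega+dK\wedge dt$, where $K=H-\sum b_i$. The set $Z$ lies
below $Y$, and $\int K<\vol Z+\eta$.

Join $\{s=0\}$ to $Y$ by a smooth family $Y_\tau$, $\tau\in[0,1]$, in
three stages. First raise the graph of $H$ from zero, and then the
functions $b_i$ from zero, applying throughout $\delta_{c_0}$ with a
small fixed $c_0$. Finally use $\delta_c(Y)$ for $c_0\leq c\leq1$. On
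$Y_\tau$ the form is $\omega+dK_\tau\wedge dt$. Since $\delta_c$
multiplies the integral of a Hamiltonian by $c^{k+1}$, we have
\[ 0\leq\int K_\tau<\vol Z+\eta\quad\text{for all }\tau. \]

Choose $P=P^k(\lambda)$ so large that all these modifications take
place over its interior. Let $\Delta\subset\{s\leq0\}$ be a smooth disc
of area less than $\eta\lambda^{-k}$ whose boundary contains
$\{0\}\times[0,1]$. Moving the face $\{0\}\times[0,1]\times P$ of
$\Delta\times P$ along $Y_\tau$ gives a family of domains $W_\tau$,
with $W_0=\Delta\times P$ and $Z$ in the interior of $W_1$. The part of
$\partial W_\tau$ corresponding to $\partial\Delta\times P$ is the
mapping torus of the time-one map $\varphi_\tau\in\Ham(P)$ of $K_\tau$.

\step{Step 2} We approximate $\varphi_\tau$ by commutators. Take a
function $0\leq\chi\leq1$, compactly supported inside $P$, with
$\int\chi>(1-\eta)\lambda^k$. Put
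\[
m_\tau=\frac{\Cal(\varphi_\tau)}{\int\chi}\leq
m:=\frac{\vol Z+\eta}{(1-\eta)\lambda^k},\qquad
\psi_\tau=\varphi_\tau\exp(-m_\tau\chi).
\]
The path $\psi_\tau$ starts at the identity and lies in the kernel of
$\Cal$. Hence the compactly supported Hamiltonian $L_\tau$ generating
it has zero mean for every $\tau$. Writing $L_\tau$ as a divergence, we
get $L_\tau=\sum_{l=1}^{2k}\{F_{l,\tau},G_l\}$. Here the $F_{l,\tau}$
are compactly supported and smooth in $\tau$, and the $G_l$ are cut-off
coordinate functions.

With the appropriate sign, $\exp(\frac\tau NL_{j\tau/N})$ differs from
\[
\prod_{l=1}^{2k}\Big[\exp\big(\pm\tau F_{l,j\tau/N}/\sqrt N\big),\,
\exp\big(G_l/\sqrt N\big)\Big]
\]
by $O(N^{-3/2})$ in every $C^r$-norm. The product of these expressions
over $j=N,\dots,1$ therefore equals $\psi_\tau\xi_\tau$, where
$\xi_\tau$ tends to the identity in $C^\infty$ as $N\to\infty$,
uniformly in $\tau$. For large $N$, generating functions give
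Hamiltonians for $\xi_\tau$ which are uniformly small, smooth in
$\tau$, and zero at $\tau=0$.

Put $h_\tau=\exp(-m_\tau\chi)\xi_\tau$. Then $\varphi_\tau h_\tau$ is a
product of $g=2kN$ commutators, depending smoothly on $\tau$, and
$h_\tau$ is generated by a Hamiltonian bounded below by
$-m-\eta\lambda^{-k}$. At $\tau=0$ the first entry of each commutator
is the identity. Prolonging the family backwards, we may assume that
the second entries also start at the identity.

\step{Step 3} Apply Construction \ref{bundle} to the pair
$\varphi_\tau,h_\tau$, but fill the hole of $\varphi_\tau$ with
$W_\tau$. The two boundaries are the same mapping torus. They are glued
by the neighbourhood theorem for hypersurfaces, applied with parameters
and relative to a neighbourhood of $\partial P$, where both sides are
products. On the rest of the base we use a fixed area form of area
$m+2\eta\lambda^{-k}$.

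The result is a smooth family of compact symplectic manifolds $E_\tau$,
all the same near the boundary. Moreover, $E_0=S(g,a)\times P$ with
$a<m+3\eta\lambda^{-k}$, and $Z\emb E_1$. The second compactly
supported cohomology of the interior is $H_{2k}(S(g,a))=0$. By Moser's
theorem, $E_1$ is symplectomorphic to $E_0$. Finally, $a\lambda^k<V$
when $\eta$ is small.\done

\section{Packings of a cube in high dimension}

\begin{definition}
The {\bf packing volume} $v(X)$ of a compact subset $X$ of a symplectic
manifold is the infimum of $\vol(Q)/N$, over all $N$ and all cubes $Q$
of the same dimension such that $N$ disjoint copies of $X$ embed into
$Q$.
\end{definition}

Clearly $v(X)\geq\vol X$, with equality for polydisks. If $N$ disjoint
copies of $X$ embed into $Y$, then $Nv(X)\leq v(Y)$. The aim of this
section is to prove the following statement.

\begin{theorem}\label{bulk}
There is $k_0$ such that $v(Z)=\vol Z$ for all $k\geq k_0$ and all
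compact sets $Z\subset\R^{2k+2}$ with connected complement.
\end{theorem}

\subsection{Half-turns generated by non-negative Hamiltonians}

\begin{lemma}\label{turns}
There are an integer $C\geq1$ and numbers $\eps_r=o(r)$ with the
following property. For any closed disc $c$ of area less than $1/4$ in
the interior of $D(1)$, and any $r$, there are a disc $c'$ disjoint
from $c$ and elements $h_0,\dots,h_r\in\Ham(D(1))$ such that:
\begin{description}
\item[(i)] $h_1,\dots,h_r$ are generated by Hamiltonians with values in
$[0,1]$, and all restrict to one and the same involution of $c\cup c'$,
exchanging $c$ and $c'$;
\item[(ii)] $\|h_0\|<\eps_r$, and $h_0h_1\cdots h_r$ is a product of
$Cr+2$ commutators.
\end{description}
\end{lemma}

\step{Proof. Step 1} Let $\eta=1/(100r)$. Choose a smooth
non-increasing function $b$ with $b(x)=-x$ for $x\leq-\eta$ and
$b(x)=0$ for $x\geq\eta$. Choose an area preserving embedding $e$ of
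$D(0.45)$ into the open upper half-plane such that
\begin{equation}\label{half}
I(e(z))/2\leq I(z)+\eta .
\end{equation}
Such a map sends concentric circles to nested loops close to the
boundaries of half-discs (\cite{Tr}, \cite[Section 3.1]{Sch}). Extend
$e$ and $-e$ to elements $x,y\in\Ham(D(1))$. Discs of equal area are
equivalent under this group. So we may assume that $c=e(D(\lambda))$
with $\lambda<1/4$, and we take $c'=-c$.

For $a\in[0.3,0.4]$ put
\[
A_a=b(I/2-a-3\eta),\qquad\alpha_a=\exp A_a,\qquad
\beta_a=\exp b(I-a).
\]
Let $B_a$ be the function equal to $b(I(z)-a)$ at the points $\pm e(z)$
and to zero elsewhere. Then
\[ \gamma_a:=\exp B_a=x\beta_ax^{-1}\cdot y\beta_ay^{-1}. \]
By \eqref{half}, $0\leq B_a\leq A_a\leq1$. The map
$\alpha_a\gamma_a^{-1}$ is generated by $A_a-B_a\circ\exp(-tA_a)$,
which therefore takes values in $[0,1]$. On $c\cup c'$ the map
$\gamma_a$ is the identity, being a full turn of each disc, while
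$\alpha_a(z)=-z$. Thus the maps $h_i=\alpha_{a_i}\gamma_{a_i}^{-1}$
satisfy (i), for any choice of the $a_i$.

\step{Step 2} The function $B_a$ is even and is supported in
$\{I/2\leq a+2\eta\}$. On this disc $\alpha_{a'}(z)=-z$ for all
$a'\geq a$, so $\gamma_a$ commutes with $\alpha_{a'}$. For
$a_1\leq\dots\leq a_r$ it follows that
\[
h_1\cdots h_r=\Big(\prod\alpha_{a_i}\Big)
\Big(\prod\gamma_{a_i}\Big)^{-1}.
\]
Fix a probability measure $\mu$ with smooth density supported in
$[0.3,0.4]$, and take for $a_i$ its $i/r$-quantiles. The function
$u(w)=\int\max(a-w,0)\,d\mu(a)$ is smooth. Put $\alpha=\exp u(I/2)$ and
$\beta=\exp u(I)$; these maps do not depend on $r$. Uniformly on the
disc,
\[
\sum A_{a_i}=r\,u(I/2)+o(r),\qquad\sum b(I-a_i)=r\,u(I)+o(r).
\]
Radial Hamiltonians commute and $\|\cdot\|$ is conjugation invariant.
Hence
\begin{equation}\label{prod}
h_0h_1\cdots h_r=\alpha^r\cdot x\beta^{-r}x^{-1}\cdot y\beta^{-r}y^{-1}
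\end{equation}
for some $h_0$ with $\|h_0\|=o(r)$.

Now $\Cal(\alpha)=2\Cal(\beta)$. By Theorem \ref{banyaga},
$\alpha\beta^{-2}$ is a product of some number $C\geq1$ of commutators.
Since $\alpha$ and $\beta$ commute, the right side of \eqref{prod}
differs from $(\alpha\beta^{-2})^r$ by two commutators.\done

\subsection{Split connections}

\begin{definition}
A connection on $\Sigma\times P^k(1)$ is {\bf split} if it vanishes
near $\partial\Sigma$ and equals $\theta_1+\dots+\theta_k$, where
$\theta_j$ depends only on the base and on the $j$-th disc, and
vanishes near the boundary of that disc.
\end{definition}

The curvature of a split connection is $\sum R(\theta_j)$, because
functions on different factors commute.

\begin{lemma}\label{copies}
Let $\sigma$ be the area form of $\Sigma=S(G,A)$, and $\theta$ a split
connection with $\sigma+R(\theta)>0$. There is a constant $A'$ such
that, for each $N$, the union of $N$ disjoint copies of
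$(\Sigma\times P^k(1),\sigma+\omega+d\theta)$ embeds into
$S(NG,NA+A')\times P^k(1)$.
\end{lemma}

\noindent{\bf Proof:} Choose a 2-form $\mu\geq0$, supported in the
interior of $\Sigma$, with $\mu+R(\tau\theta)\geq0$ for all
$\tau\in[0,1]$. Place $N$ disjoint copies of $\Sigma$ in $S(NG,NA+1)$,
and add $\mu$ to the area form on the first copy. Switch on the
connection over this copy, along the path $\tau\theta$. Then move $\mu$
to the second copy by linear interpolation, switch on the connection
there, and so on. At the end move the extra area off all the copies.

This is a path of symplectic forms which starts at the product form on
$S(NG,NA+A')\times P^k(1)$, where $A'=1+\int\mu$. The last form
contains the required copies. The derivative of the path has a
primitive which vanishes near the boundary of the base. Near the
boundary of the $j$-th disc, this disc splits off as a symplectic
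factor, and the primitive is pulled back from the other factor. So the
Moser vector field is tangent to every boundary face, and its flow
identifies the first form with the last.\done

\subsection{Proof of Theorem \ref{bulk}}

\step{Step 1} Put $f(g,a)=v(S(g,a)\times P^k(1))$. Then $f(0,a)=a$, and
\begin{equation}\label{scale}
v(S(g,\lambda a)\times P^k(\lambda))=\lambda^{k+1}f(g,a),\qquad
Nf(g,a)\leq f(Ng,Na+1).
\end{equation}
Define the cost of a handle as
\[
\kappa=\sup_{g\geq1,\ a>0}\frac{f(g,a)-a}{g}\in[0,\infty].
\]
By Theorem \ref{genus} and \eqref{scale}, it suffices to show that
$\kappa=0$ for large $k$.

Fix $g$, and let $r=2g+1$. Suppose that for every disc $c$ of area less
than $1/4$ there are $h_0,\dots,h_r$ satisfying (i) of Lemma
\ref{turns}, such that $\|h_0\|<\eps$ and $h_0\cdots h_r$ is a product
of $p$ commutators. We claim that
\begin{equation}\label{key}
f(g,a)\leq a+16\eps+\frac{16\kappa p}{k}\quad\text{for all }a>0,
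\end{equation}
where the last term is omitted if $p=0$.

\step{Step 2} We first work with a two-dimensional fibre. Fix
$\lambda<1/4$ and four disjoint discs $c_1,\dots,c_4$ of area $\lambda$
inside $D(1)$. Apply Construction \ref{bundle} to the product of the
four corresponding relations. This gives a $D(1)$-bundle $E$ over a
surface $\Sigma$ of genus $4p$. Its curvature is bounded below by a
non-positive form of integral $-4\eps$, supported in the holes.

We arrange that all holes lie in one disc $\Delta\subset\Sigma$. Inside
$\Delta$ we choose a disc $\Delta_0$ without holes, and disjoint discs
$\Delta_1,\dots,\Delta_4$, each meeting $\Delta_0$ along an arc. The
disc $\Delta_i$ contains exactly the $r$ holes whose holonomies, read
from $\Delta_0$, are the maps $h_1,\dots,h_r$ belonging to $c_i$.

Over $\Delta_i$ with its holes removed, the parallel transports of
$c_i$ sweep out the product of $c_i$ with a double cover of the base.
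This cover is non-trivial around each of the $2g+1$ holes, so it is
connected and has genus $g$. Attach to it the sheet
$\Delta_0\times c_i$. The four sets thus obtained have disjoint
interiors. Suppose that the area form gives $\Delta_0$ area greater
than $\lambda a$. Then we have found four disjoint copies of
$S(g,\lambda a)\times D(\lambda)$ in the flat part of $E|_\Delta$.

\step{Step 3} By Theorem \ref{banyaga}, $E$ is trivial relative to its
boundary. So $\omega_E=\omega+d\theta$, where $\theta$ vanishes near
the boundary. Choose diffeomorphisms $\psi_1,\dots,\psi_k$ of $\Sigma$,
equal to the identity near $\partial\Sigma$, such that the discs
$\psi_j^{-1}(\Delta)$ are disjoint. Let $\theta_j$ be $\psi_j^*\theta$
acting on the $j$-th factor of $P^k(1)$. Note that all the $\theta_j$
use the same $4p$ handles.

For any $A>k(\lambda a+4\eps)$ there is an area form $\sigma$ of area
$A$ such that $\sigma+\sum R(\theta_j)>0$ and each
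$\psi_j^{-1}(\Delta_0)$ has area greater than $\lambda a$. Let $E'$ be
$\Sigma\times P^k(1)$ with the form $\sigma+\omega+\sum d\theta_j$. By
Lemma \ref{copies}, $Nv(E')\leq f(4pN,NA+A')$ for all $N$. Hence
\[ v(E')\leq A+4p\kappa . \]

Over the disc $\psi_j^{-1}(\Delta)$ the connections $\theta_l$ with
$l\neq j$ are flat, and therefore trivial. This part of $E'$ is thus
the product of $E|_\Delta$ and $P^{k-1}(1)$. By Step 2, it contains
$4\cdot4^{k-1}$ disjoint copies of $S(g,\lambda a)\times P^k(\lambda)$.
Summing over $j$ and using \eqref{scale}, we get
\[ k\,4^k\lambda^{k+1}f(g,a)\leq k(\lambda a+4\eps)+4p\kappa. \]
Letting $\lambda\to1/4$ proves \eqref{key}.

\step{Step 4} First take $h_0=(h_1\cdots h_r)^{-1}$, so that $p=0$ and
$\eps=r+1$. Then \eqref{key} gives $f(g,a)\leq a+64g$, and $\kappa$ is
finite.

Next apply \eqref{key} in genus $Ng$, with the data of Lemma
\ref{turns}:
\[
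Nf(g,a)\leq f(Ng,Na+1)\leq
Na+1+16\eps_{2Ng+1}+\frac{16\kappa}{k}\big(C(2Ng+1)+2\big).
\]
Dividing by $N$ and passing to the limit, we find
$\kappa\leq32C\kappa/k$. Therefore $\kappa=0$ as soon as $k>32C$.\done

\section{Products with a small two-torus}

Theorem \ref{bulk} places many copies of a set in a large cube. We now
use it to place a single set in a manifold of barely larger volume.

\subsection{Winding}

\begin{lemma}\label{wind}
Let $X$ be a compact subset of a symplectic manifold $F$. Let $h$ be a
compactly supported Hamiltonian diffeomorphism such that
$X,h(X),\dots,h^{N-1}(X)$ are disjoint. Then
$D(A)\times X\emb T^2(\eps)\times F$ whenever $A<N\eps$.
\end{lemma}

\noindent{\bf Proof:} Let $h_t$ be the flow of a 1-periodic Hamiltonian
$H_t$ with $h_1=h$. The map
\[ (s,t,z)\mapsto(s+H_t(h_tz),\,t,\,h_tz) \]
is a symplectomorphism of $\R^2\times F$. Restrict it to
$(0,\eps)\times(0,N)\times O$, where $O$ is a small neighbourhood of
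$X$, and project to $(\R/\eps\Z)\times(\R/\Z)\times F$. If two points
have the same image, then $t'=t+j$ and $h^jz'=z$ for an integer $j$
with $|j|<N$. Hence $j=0$, $z'=z$ and $s'=s$.\done

\begin{definition}
A sequence $F_i$ of $2m$-dimensional symplectic manifolds of finite
volume is {\bf long} if $\vol F_i\to\infty$ and, for every $\lambda>0$,
there are embeddings $D(A_i)\times P^{m-1}(\lambda)\emb F_i$ filling a
fraction of the volume which tends to 1.
\end{definition}

The next statement is Schlenk's theorem that thin polydisks
asymptotically fill any connected symplectic manifold.

\begin{theorem}\label{schlenk}
(\cite[Theorem 3 and Chapter 6]{Sch})
If $(F,\omega)$ is connected and has finite volume, and $c_i\to\infty$,
then the sequence $(F,c_i\omega)$ is long.\done
\end{theorem}

\subsection{Conical sets}

To apply Lemma \ref{wind}, we need the copies in a packing to be
iterates of one map. We ensure this for sets which can be shrunk inside
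themselves.

\begin{definition}
A compact set $X\subset\R^{2m}$ is {\bf conical} if
$\delta_c(X)\subset X$ for $0\leq c\leq1$, and $\delta_0(X)$ is a
segment.
\end{definition}

\begin{remark}\label{conn}
The complement of a conical set is connected. Indeed, a point of the
complement which is off the $t$-axis goes to infinity under $\delta_c$,
$c\geq1$, without meeting $X$.
\end{remark}

\begin{proposition}\label{cycle}
Let $X\subset\R^{2m}$ be conical, with $v(X)=\vol X>0$. Let $F_i$ be a
long sequence of dimension $2m$, and $\eps_i>0$. Then there are
embeddings $D(A_i)\times X\emb T^2(\eps_i)\times F_i$ filling a
fraction of the volume which tends to 1.
\end{proposition}

\step{Proof. Step 1} Fix $\eta>0$, and disjoint embeddings
$e_1,\dots,e_N$ of $X$ into the interior of a cube $Q$, with
$N\vol X>(1-\eta)\vol Q$. We claim that some compactly supported
Hamiltonian diffeomorphism $\tau$ of $\R^{2m}$ permutes the images
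cyclically.

For small $\rho$ the $e_j$ are defined, and disjoint, on the
$3\rho$-neighbourhood of $X$. Let $O$ be the $\rho$-neighbourhood of
$X$, and $B$ the closed $2\rho$-neighbourhood of the segment
$\delta_0(X)$. For $c\leq1$ the map $\delta_c$ is 1-Lipschitz, so it
sends $O$ into itself. In particular, $O$ is contractible. The maps
$c^{-1/2}e_j\circ\delta_c$ form an isotopy of $N$ disjoint symplectic
embeddings of $O$. For small $c$ they depend only on the restrictions
of the $e_j$ to $B$.

The set $B$ is convex. By the Alexander trick, any two symplectic
embeddings of $N$ disjoint copies of $B$ into $\R^{2m}$ are isotopic.
Hence $(e_1,\dots,e_N)$ and $(e_2,\dots,e_N,e_1)$ are isotopic on $O$.
As $O$ is contractible, this isotopy is induced near $X$ by an ambient
Hamiltonian isotopy. This gives $\tau$.

\step{Step 2} Let $w$ be an even multiple of the side of $Q$, large
compared with the support of $\tau$. Since $F_i$ is long, it contains
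an open box $(0,\ell_i)\times(0,w)^{2m-1}$, tiled by translates of $Q$,
which fills a fraction of $F_i$ tending to 1. Put the given $N$ copies
of $X$ in each tile. Let $\tau$ act around one central tile. Empty the
other tiles which meet its support, and one further tile. The number of
emptied tiles does not depend on $i$.

The adjacency graph of the tiles is a grid with an even side, so it has
a cycle passing once through every vertex. The contents of a tile can
be slid into an adjacent empty tile by a cut-off translation. Doing
this along the cycle, one tile at a time, we get a Hamiltonian
diffeomorphism $\varphi$ which translates the contents of each occupied
tile to the next occupied one. Then $h=\tau\varphi$ permutes all the
copies of $X$ in a single cycle. For large $i$ their number exceeds
$(1-\eta)\vol F_i/\vol X$, and Lemma \ref{wind} applies.\done

\medskip

Taking $X=P^m(\lambda)$, we obtain the following.

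\begin{corollary}\label{long}
If $F_i$ is long and $\eps_i\vol F_i\to\infty$, then
$T^2(\eps_i)\times F_i$ is long.\done
\end{corollary}

\begin{lemma}\label{hull}
For any $V>a\lambda^k$ there is a conical set $X\subset\R^{2k+2}$ with
$\vol X<V$ and $S(g,a)\times P^k(\lambda)\emb X$.
\end{lemma}

\noindent{\bf Proof:} Let $z_1=(x_1,y_1)$ be the first coordinate plane
of $\R^{2k}$, and $\rho_u$ the flow of $I(z_1)$. Choose a box
$B\subset\{y_1>0\}$ with $P^k(\lambda)\emb B$, contained in a box $B'$
which contains the origin and satisfies $a\vol B'<V$. Note that $B$ and
$\rho_{1/2}(B)$ are disjoint.

Attach $g$ pairs of thin bands to the side $s=0$ of the rectangle
$[-a,0]\times[0,1]$. Each pair lies over its own interval of the
$t$-axis, in which we fix $t_1<t_2<t_3<t_4$. The first band rises
vertically at $t_1$ to a small height $\nu$, runs horizontally, and
descends at $t_3$. The second does the same from $t_2$ to $t_4$, at
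height $2\nu$. The result is an immersed surface $\Sigma$ of genus $g$
and area greater than $a$. Each pair has one crossing, near $t=t_2$.

Let $\psi_1,\psi_2\geq0$ be functions of $t$ with integral 1. We take
$\psi_1$ supported strictly between the vertical pieces at $t_1$ and
$t_2$, and $\psi_2$ strictly between those at $t_2$ and $t_3$. To the
product of a band with $B$ apply the symplectomorphism
\[
(s,t,z)\mapsto\big(s+\phi(t)I(z_1),\,t,\,\rho_{u(t)}z\big),\qquad
u(t)=\int_0^t\phi,
\]
with $\phi=(\psi_1+\psi_2)/2$ for the first band and $\phi=\psi_2$ for
the second. Near the ends of a band this map is the identity, because
$u$ is an integer there. The bands stay in $\{s\geq0\}$. At the
crossing the two fibres are now $\rho_{1/2}(B)$ and $B$, which are
disjoint. After the crossing the second band lies above the first,
because its function $\phi$ is at least as large. So $\Sigma\times B$
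is embedded.

Its image lies in the union $X$ of $[-a,0]\times[0,1]\times B'$ and the
$2g$ sets
\[
\{0\leq s-\phi(t)I(z_1)\leq3\nu,\quad0\leq t\leq1,\quad|z|\leq R\},
\]
where $R=\max_B|z|$. The set $X$ is conical, and its volume is
$a\vol B'+O(\nu)$.\done

\begin{theorem}\label{thin}
Let $n\geq n_0:=k_0+2$. Let $Z\subset\R^{2n}$ be a compact set with
connected complement, and $V>\vol Z$. There is a compact set $Y$, with
arbitrarily small contractible neighbourhoods, such that $Z\emb Y$ and
the following holds. If $F_i$ is a long sequence of dimension $2n-2$
and $\eps_i\vol F_i\geq V$, then $Y\emb T^2(\eps_i)\times F_i$ for all
large $i$.
\end{theorem}

\noindent{\bf Proof:} By Theorem \ref{genus} and Lemma \ref{hull},
\[
Z\emb S(g,a)\times P^{n-2}(\lambda)\times D(\lambda)
\emb X\times D(\lambda)=:Y,
\]
where $X\subset\R^{2n-2}$ is conical and $\lambda\vol X<V$. By Remark
\ref{conn} and Theorem \ref{bulk}, $v(X)=\vol X$. It remains to apply
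Proposition \ref{cycle}.\done

\section{Teichm\"uller space and the proof of the main theorem}
\label{sec-teich}

\subsection{Orbits of the mapping class group}

For a torus, every K\"ahler form is symplectomorphic to a linear one
(see \cite{EV1}). Let $\Teich(V)$ be the space of linear symplectic
forms with a given orientation and volume $V$. It equals
$SL(2n,\R)/Sp(2n,\R)$, and $\Gamma=SL(2n,\Z)$ acts on it.

For a hyperk\"ahler manifold, let $\Teich(V)$ be the connected
component, determined by the complex structure of $M$, of the space of
symplectic forms of K\"ahler type and volume $V$ modulo isotopy. Let
$q$ be the Bogomolov--Beauville--Fujiki form. By a theorem of Amerik
and Verbitsky (\cite[Theorem 1.1]{AV}), taking the cohomology class
identifies $\Teich(V)$ with a positive level set of $q$, that is, with
$SO^\circ(3,b_2-3)/SO^\circ(2,b_2-3)$. The diffeomorphisms preserving
this component act on it through a subgroup $\Gamma$ of finite index in
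$O(H^2(M,\Z),q)$ (\cite{Ve}).

\begin{theorem}\label{orbits}
For a torus of dimension at least 4, and for a hyperk\"ahler manifold
with $b_2\geq5$, the complement of a non-empty $\Gamma$-invariant open
subset of $\Teich(V)$ consists of finitely many $\Gamma$-orbits of
rational forms.
\end{theorem}

\noindent{\bf Proof:} The orbit of an irrational form is dense by
\cite[Theorem 9.2]{EV1}. In both cases $\Teich(V)=G/H$, where $G$ is
simple and $H$ is a maximal connected subgroup, semisimple and without
compact factors. For such a pair, every $H$-orbit in the quotient of
$G$ by a lattice is closed or dense (\cite{Ra}), and any infinite union
of closed orbits is dense (\cite{MS}, together with the non-divergence
theorem of \cite{DM}). This gives the finiteness.\done

\subsection{Proof of Theorem \ref{main}}

\step{Step 1} Fix $V'$ with $\vol Z<V'<V$, and let $Y$ be given by
Theorem \ref{thin} for $Z$ and $V'$. The set of $\omega\in\Teich(V)$
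with $Y\emb(M,\omega)$ is $\Gamma$-invariant. It is open, by Moser's
argument on a contractible neighbourhood of the image of $Y$. By
Theorem \ref{orbits}, we only need to show that it is non-empty.

For a torus, let $F_i$ be rescalings of the standard $T^{2n-2}$ with
volumes tending to infinity, and put $\eps_i=V/\vol F_i$. By Theorems
\ref{schlenk} and \ref{thin}, $Y\emb T^2(\eps_i)\times F_i$ for large
$i$, as required.

\step{Step 2} Let $M$ be hyperk\"ahler, and $n=2d$. Since $b_2\geq5$,
some deformation of $M$ has a non-trivial nef line bundle which is
isotropic for $q$. By the hyperk\"ahler SYZ theorem, this deformation
admits a Lagrangian fibration $\pi:M\to B$ over a projective variety of
dimension $d$ (\cite[Theorem 1.2 and the proof of Corollary 1.3]{EM},
\cite{OAI}). Let $\gamma$ be a K\"ahler form on it, and $\beta$ a
positive multiple of a Fubini--Study form on $B$.

A smooth fibre $T$ is a complex torus, and the restriction map
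$H^2(M,\R)\to H^2(T,\R)$ has rank one (\cite{Ma}). Hence the K\"ahler
form $\gamma_T=\gamma|_T$ is rational. By Moser's theorem and the
normal form of an integral skew-symmetric matrix, $(T,\gamma_T)$ is
symplectomorphic to a product $T^2(a_1)\times\dots\times T^2(a_d)$.

Normalize $\beta$ so that $\vol(B,\beta)\vol(T,\gamma_T)=V$. The forms
\[ \omega_\eps=\eps^{-1}\pi^*\beta+\eps\gamma \]
are K\"ahler, and their volumes tend to $V$ as $\eps\to0$. Thus
$c_\eps\omega_\eps\in\Teich(V)$ for some $c_\eps\to1$.

\step{Step 3} The regular values of $\pi$ in the smooth part of $B$
form a connected manifold of full measure. Choose in it a smoothly
embedded closed ball $B_0$, and a slightly smaller open ball $B_1$,
with $\vol(B_1,\beta)\vol(T,\gamma_T)>V'$.

Parallel transport along the radii of $B_0$, for the connection defined
by $\gamma$, identifies $\pi^{-1}(B_0)$ with $B_0\times T$. In this
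trivialization $\gamma=\gamma_T+d\theta$, where $d\theta$ vanishes on
the fibres. For small $\eps$ the forms
\[
\eps^{-1}\beta+\eps(\gamma_T+\tau\,d\theta),\qquad0\leq\tau\leq1,
\]
are symplectic, and the projection of their Moser vector field to $B_0$
is $O(\eps^2)$. So the trajectories starting over $B_1$ stay over
$B_0$. We obtain a symplectic embedding of
\[
T^2(c_\eps\eps a_1)\times F_\eps,\qquad
F_\eps=\prod_{l=2}^dT^2(c_\eps\eps a_l)\times(B_1,c_\eps\eps^{-1}\beta),
\]
into $(M,c_\eps\omega_\eps)$.

\step{Step 4} Let $\eps$ run through a sequence tending to zero. The
rescaled balls $B_1$ form a long sequence by Theorem \ref{schlenk}. The
product with $j$ of the two-tori has volume of order $\eps^{j-d}$,
which tends to infinity for $j<d$. Applying Corollary \ref{long} $d-1$
times, we see that $F_\eps$ is long. For small $\eps$ the volume of
$T^2(c_\eps\eps a_1)\times F_\eps$ exceeds $V'$. Theorem \ref{thin} now
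gives $Y\emb(M,c_\eps\omega_\eps)$, and Theorem \ref{main}
follows.\done

\end{document}
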